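\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\JJ{{\mathcal J}}
\def\LL{{\mathcal L}}
\def\HH{{\mathcal H}}
\def\OO{{\mathcal O}}
\def\UU{{\mathcal U}}
\def\NN{{\mathcal N}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\tr{\mathrm{tr}\,}
\def\eps{\epsilon}

\begin{document}
\title[The Fractal Weyl Exponent for Generic Holomorphic Maps]{The Fractal Weyl Exponent for Generic Holomorphic Perturbations of Hyperbolic Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christianson conjectured that the Ruelle zeta function of a hyperbolic rational map with a Cantor Julia set of dimension $\delta$ has at least $cr^{1+\delta}$ zeros up to height $r$ near the imaginary axis. We prove that this exponent is attained by almost every small holomorphic perturbation of any such map. For each $\alpha>0$ and all large $T$, the disc $|s-iT|\le T^\alpha$ contains at least $T^{\delta-o(1)}$ zeros, which matches the upper bound as $\alpha\to0$. The weight is the geometric one, and the perturbation is a single entire function, independent of $T$. The conjecture for the rational maps themselves, and for strips of fixed width, remains open.
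\end{abstract}
\maketitle

\section{Introduction}
The fractal Weyl law \cite{LSZ} predicts that the density of scattering resonances is governed by the dimension of the trapped set. Upper bounds of this kind go back to Sj\"ostrand \cite{Sj1} and Zworski \cite{Zw}, and are now known in many settings (see \cite{GLZ,DD,Dy,Cu,So}). Matching lower bounds have been found in exactly solvable models \cite{NZ}.

Conformal dynamics gives a natural test of the prediction. Let $f$ be holomorphic and expanding near an invariant Cantor set $\JJ$ of Hausdorff dimension $\delta$. The zeta function
\begin{equation}\label{zeta}
Z(s)=\exp\Big(-\sum_{j\ge1}\frac1j\sum_{x\in\JJ,\ f^j(x)=x}\frac{|(f^j)'(x)|^{-s}}{|1-(f^j)'(x)^{-1}|^2}\Big),\qquad \Re s\gg0,
\end{equation}
is entire, and its zeros play the role of resonances. Let $N_\alpha(r)$ count the zeros with $|\Re s|\le|\Im s|^\alpha$ and $1\le|s|\le r$. For hyperbolic rational maps, Christianson \cite{Ch}, extending work of Strain and Zworski \cite{SZ}, proved the bound $O(r^{1+\delta})$ in vertical strips, and
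\[
N_\alpha(r)\le Cr^{1+2\alpha+\delta(1-\alpha)}.
\]
He conjectured that the exponent $1+\delta$ is sharp in wide strips. His lower bounds are $\Omega(r^{1-\eps})$ in strips, as in \cite{GZ}, and $cr$ in logarithmic regions. To our knowledge, no lower bound involving $\delta$ has appeared in the literature for any such $f$.

Fix a hyperbolic rational map $f_0$ whose Julia set is a Cantor set contained in $\{|z|<R_0\}$. An example is $z^2+c$ with $c$ outside the Mandelbrot set. Fix numbers $\kappa_j$ with
\begin{equation}\label{kappa}
\kappa_j\ge\exp(-C(1+j)^C),\qquad \sum_j\kappa_jR_0^j\ \text{ sufficiently small},
\end{equation}
for instance a small multiple of $e^{-j^2}$. Let $\omega_0,\omega_1,\ldots$ be independent and uniformly distributed in the unit disc, and put
\[
f_\omega(z)=f_0(z)+\sum_{j\ge0}\omega_j\kappa_jz^j .
\]
The Julia set persists as a repeller $\JJ$ of $f_\omega$, with dimension $\delta=\delta(\omega)$ and zeta function $Z=Z_\omega$. Write $\NN(T,K)$ for the number of zeros in $|s-iT|\le K$, with multiplicity.

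\begin{theorem}\label{main}
For almost every $\omega$, and all $\alpha\in(0,1)$ and $\eps>0$,
\[
T^{\delta-\eps}\le\NN(T,T^\alpha)\le CT^{\delta+(3-\delta)\alpha}
\]
for all sufficiently large $T$.
\end{theorem}

Packing the region $|\Re s|\le|\Im s|^\alpha$ with discs of radius $T^{\alpha'}$, $\alpha'\to0$, and covering it with discs of radius $T^\alpha$, gives the following.

\begin{corollary}
For almost every $\omega$ we have $N_\alpha(r)\ge r^{1+\delta-o(1)}$ for each $\alpha>0$, and
\[
\lim_{\alpha\to0}\liminf_{r\to\infty}\frac{\log N_\alpha(r)}{\log r}
=\lim_{\alpha\to0}\limsup_{r\to\infty}\frac{\log N_\alpha(r)}{\log r}=1+\delta .
\]
\end{corollary}

The upper bound is essentially that of \cite{Ch}; the lower bound is new. Nonnenmacher \cite{No} suggested that a proof of the fractal Weyl law might require genericity. Small random perturbations are known to produce Weyl laws for non-selfadjoint operators \cite{HS,Sj2}. Analyticity is the obstacle here. At height $T$ there are $T^\delta$ relevant pieces of $\JJ$, and a holomorphic perturbation that treats them independently is exponentially small in a fixed power of $T$. We can afford only $T^\eps$ parameters.

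The proof has two parts. Section \ref{sec-red} shows that it suffices to find one complex polynomial perturbation of degree $T^{C\eps}$ for which the determinant is large. This is a quantitative form of the cross theorem of Siciak \cite{Si}. Complex parameters were used for lower bounds on resonances in \cite{Chr,BN,Je}.

Sections \ref{sec-words}--\ref{sec-det} construct the perturbation. It damps all orbits except those that alternate between a common set of $T^{\delta-C\eps}$ words, the \emph{hub}, and one of $O(\log T)$ families of connecting words, the \emph{bridges}. Each bridge has only $T^{C\eps}$ parameters, yet it can be tuned to have large rank between any two given subspaces. Each new bridge therefore removes a fixed fraction of the remaining small singular values. This last iteration follows a scheme of Sj\"ostrand \cite{Sj2}.

\section{Review of Cantor repellers}
We refer to \cite{PU} for background. The Julia set of $f_0$ has an arbitrarily small neighbourhood $\Omega$, a finite union of Jordan domains with disjoint closures, such that $f^{-1}(\Omega)\Subset\Omega$ and each component of $f^{-1}(\Omega)$ is mapped conformally onto a component of $\Omega$. To obtain it, take a high preimage of the complement of a disc around the attracting fixed point and fill in the holes. The smallness in \eqref{kappa} is such that this persists for $f=f_\omega$ whenever all $|\omega_j|<2$. Preimages are always taken in $\Omega$.

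The components of $\Omega_j=f^{-j}(\Omega)$ are the \emph{cells of depth} $j$. They have diameter at most $Ce^{-cj}$, and $\Omega_j$ contains the $ce^{-Cj}$-neighbourhood of $\JJ=\bigcap\Omega_j$. Inverse branches contract the hyperbolic metric of $\Omega$ uniformly, and we may assume they have bounded distortion. The dimension $\delta(\omega)$ is positive and continuous. For an inverse branch $g$ put $\xi_g=g''/g'$. These functions are uniformly bounded, and
\begin{equation}\label{chain}
\xi_{g\circ g_1}=\xi_{g_1}+g_1'\cdot\xi_g\circ g_1 .
\end{equation}

\begin{lemma}\label{runge}
Let $j,H\ge1$. Suppose that on each cell of depth $j$ the function $\phi$ agrees with some function holomorphic and bounded by $1$ on $\Omega_1$. Then $\phi$ is within $e^{-H}$, on $\Omega_{j+2}$, of a polynomial of degree at most $C^jH$ with coefficients at most $\exp(C^jH)$.
\end{lemma}
\begin{proof}
By the Bernstein--Walsh theorem \cite{Ra}, a function holomorphic and bounded by $e^H$ on $\Omega_1$ is within $e^{-H}$, on $\Omega_2$, of a polynomial of degree at most $CH$ with coefficients at most $e^{CH}$. If $e$ is a cell of depth $j$ inside the cell $e_1$ of depth one, then $1_e=1_{e_1}\cdot1_{f(e)}\circ f$. Replace $1_{f(e)}$ by an approximating polynomial and apply the theorem to the result. By induction this proves the lemma for indicator functions. Multiply by the given functions, sum over the at most $C^j$ cells, and apply the theorem once more.
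\end{proof}

Points of $\JJ$ and inverse branches are labelled by itineraries, and so depend holomorphically on $\omega$. Let $\partial_h$ denote the derivative in the direction of a polynomial $h$. For $x\in\JJ$ we have $\partial_hx=O(\sup_\JJ|h|)$. Let $\phi$ be locally constant on $\JJ$ and let $i=1$ or $2$. Apply Runge's theorem to the function equal to $\phi(x_e)f'(x_e)(z-x_e)^i/i!$ on each small cell $e\ni x_e$. This gives polynomials $h$ for which
\begin{equation}\label{vary}
\partial_h\big(\log f'(x)\big)\approx\phi(x)\quad(i=1),\qquad
\partial_h\big((f''/f')(x)\big)\approx\phi(x)\quad(i=2),
\end{equation}
uniformly on $\JJ$ and with arbitrarily small error.

The next lemma is a transversality statement in the spirit of \cite{Ts}.

\begin{lemma}\label{trans}
Let $g,\tilde g$ be inverse branches of the same iterate of $f$ at $x\in\JJ$ whose first steps differ. Then $\PP(|\xi_g(x)-\xi_{\tilde g}(x)|\le r)\le Cr^2$.
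\end{lemma}
\begin{proof}
Let $x_j$ and $\tilde x_j$, $j\ge1$, be the two backward orbits. By \eqref{chain},
\[
\xi_g(x)=-\int\frac{f''}{f'}\,dm_g,\qquad m_g=\sum_j\frac{\delta_{x_j}}{(f^j)'(x_j)} .
\]
One of $x_1,\tilde x_1$, say $x_1$, is not periodic. It occurs once in the first orbit and at most once in the second. In the second it has strictly smaller mass, since $x$ must then be a repelling periodic point. Hence $m_g\ne m_{\tilde g}$, and the same holds for infinite orbits.

By \eqref{vary} and compactness there are finitely many polynomials $h$ such that one of them always satisfies $|\partial_h(\xi_g(x)-\xi_{\tilde g}(x))|\ge c$. Second derivatives are bounded, so the estimate follows by integrating in finitely many coordinates.
\end{proof}

We now extract a subsystem of almost full dimension. For a word $w=a_1\cdots a_j$ write $g_w=g_{a_1}\circ\cdots\circ g_{a_j}$ and $\xi_w=\xi_{g_w}$.

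\begin{proposition}\label{alphabet}
Fix $\eps>0$ and $q_*$. Almost every parameter has a neighbourhood $\OO$ for which there are a component $V$ of $\Omega$, numbers $N$ and $\rho$, and inverse branches $g_a:V\to V$ of $f^N$, $a\in\mathcal A$, with attractor $\Lambda$, such that on $\OO$:
\begin{itemize}
\item[(a)] $\rho^{1+\eps^2}\le|g_a'|\le\rho$ and $|\mathcal A|\ge\max(q_*,2\rho^{-\delta+\eps})$;
\item[(b)] $|\xi_u-\xi_{u'}|\ge c>0$ on $\Lambda$ whenever $u,u'$ have equal length and different last letters;
\item[(c)] the sets $f^j(\Lambda)$, $0\le j<N$, are disjoint.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\gamma\ll\eps^2$ and work in a small open set of parameters. Apply the Shannon--McMillan--Breiman and Birkhoff theorems to the measure of maximal dimension. For large $N_1$ this gives $q_1\ge\rho_1^{-\delta+C\gamma}$ branches $V\to V$ of $f^{N_1}$ with $\rho_1^{1+\gamma}\le|g_a'|\le\rho_1$. We may assume that derivatives of branches of length at most $N_1$ vary by a factor at most $\rho_1^{-\gamma}$ over the open set.

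Call $a\ne a'$ \emph{close at} $b$ if $|\xi_a-\xi_{a'}|\le\rho_1^{1-\gamma}$ at the fixed point of $g_b$. Let $g$ consist of the initial steps common to $a$ and $a'$. By \eqref{chain} and Lemma \ref{trans}, closeness has probability at most $C\rho_1^{2-4\gamma}|g'|^{-2}$. Comparing areas shows that at most $C\rho_1^{-2-2\gamma}|g'|^2$ branches $a'$ begin with $g$. By Markov's inequality and Borel--Cantelli, almost surely there are at most $q_1^2\rho_1^{-8\gamma}$ close triples for all large $N_1$.

Let $\mathcal B$ be a set of at least $q_1/2$ letters $b$, each having at most $2q_1\rho_1^{-8\gamma}$ close pairs. By Tur\'an's theorem, for each $b\in\mathcal B$ there is a set $\mathcal B_b\subset\mathcal B$ of at least $q_1\rho_1^{9\gamma}$ letters, no two of which are close at $b$. Allow $a$ to precede $b$ if $a\in\mathcal B_b$. This graph has spectral radius at least $q_1\rho_1^{9\gamma}$. The loops of a suitable large length at a suitable vertex therefore satisfy (a), with room to spare.

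They also satisfy (b). Two distinct words last differ in letters $a,a'\in\mathcal B_b$ followed by the same $b$. On $g_b(V)$ we have $|\xi_a-\xi_{a'}|\ge\rho_1^{1-\gamma}-C\rho_1$, and earlier letters contribute $O(\rho_1)$ in \eqref{chain}.

For (c), fix two loops $a_0,a_1$ and a large $m$. Take as letters the words $a_0^{3m}a_1w$, where $w$ consists of $m^2$ loops and its $f$-itinerary never follows the periodic itinerary of $a_0$ for the duration of $m$ loops. Most $w$ qualify. Long runs along this periodic itinerary now end at a fixed time modulo $N$, which gives (c). All three properties persist for nearby parameters.
\end{proof}

\section{The transfer operator and complex perturbations}\label{sec-red}
Identify $\mathbb C$ with $\{(z,\bar z)\}\subset\mathbb C^2$, and extend $f$ as the pair $(f,\bar f)$, where $\bar f(z)=\overline{f(\bar z)}$. For an inverse branch $(g,\tilde g)$ of this or a nearby pair, put $[g']=(g'\tilde g')^{1/2}$. We usually write only the first coordinate. As in \cite{Ch}, let
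\[
\LL(s)\varphi=\sum_g[g']^s\,\varphi\circ g .
\]
Let $\UU_r$ be the union of the bidiscs of hyperbolic radius $r$ centred at $(x,\bar x)$, $x\in\JJ$. The branches map $\UU_r$ into $\UU_{\vartheta r}$ for a fixed $\vartheta<1$, even after a perturbation of size $o(r)$.

Covering $\UU_{\vartheta r}$ by $O(r^{-\delta})$ balls, as in \cite{GLZ,Ch}, shows that restriction between the Bergman spaces of $\UU_r$ and $\UU_{\vartheta r}$ has $j$th singular value at most $C\exp(-c\sqrt{jr^\delta})$. Thus $\LL(s)$ is trace class. Its determinant $\det(I-\LL(s))$ is given by the periodic orbit formula \cite{Ru,BJ}, which for $(f,\bar f)$ is \eqref{zeta}.

Take $K=T^\alpha$ and $r=K/T$. For $|s-iT|\le10K$ the weights are $O(e^{CK})$, so Weyl's inequality gives
\begin{equation}\label{upper}
\log|Z(s)|\le CK^3(T/K)^\delta .
\end{equation}
Since $|\log Z|\le1$ for $\Re s\ge C$, Jensen's formula yields the upper bound in Theorem \ref{main}. Conversely, large values of $Z$ force many zeros.

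\begin{lemma}\label{few}
For $|s-iT|\le T^{\alpha/2}$ we have $\log|Z(s)|\le C(\NN(T,T^\alpha)+1)\log T$.
\end{lemma}
\begin{proof}
On $|s-iT|<K$ write $Z$ as a finite Blaschke product times $e^H$. By \eqref{upper}, $\Re H\le T^4$. Let $s_0=iT+3\sqrt K$. On $|s-s_0|\le\sqrt K$ we have $|\Re H|\le C(\NN+1)\log T$. By the Borel--Carath\'eodory inequality, $|H-H(s_0)|$ is at most $C(\NN+1)\log T$ at distance $\sqrt K/2$ from $s_0$, and at most $T^5$ at distance $K/2$. Apply the three circles theorem at distance $4\sqrt K$. The outer bound enters with exponent $O(1/\log T)$ and so costs only a constant factor.
\end{proof}

Let $D=\lceil T^{C_0\eps}\rceil$, where $C_0$ is a large constant depending only on $f_0$. Let $\mathcal P_T$ be the set of polynomials of degree at most $D$ whose coefficients lie in $2^{-D^2}\mathbb Z[i]$ and have modulus at most $e^D$. Put $\UU=\UU_{C_1/T}$ with $C_1$ large, and
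\[
\tau_*=1-iT^{-2\eps}.
\]

\begin{proposition}\label{centre}
Let $\eps=1/k$ with $k$ a large integer. For almost every $\omega$ and every large integer $T$ there is $h\in\mathcal P_T$ with the following properties. The determinant $Z(s,\tau)$ of the pair $(f+\tau h,\bar f+\tau\bar h)$ on $\UU$ is defined and holomorphic for $|\tau|\le10$. It is bounded by $2$ when $\Re s\ge T^{4\eps}$ and $|\Im s|\le2T$. Finally,
\[
\log|Z(iT,\tau_*)|\ge T^{\delta-C_0\eps}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{centre}]
Fix rational $\alpha\in(0,1)$ and $\delta'>0$. Let $\mathcal E_T$ be the closed set of parameters for which $\log|Z_\omega|\le T^{\delta'}$ on $|s-iT|\le T^{\alpha/2}$. By Lemma \ref{few} it suffices to show that almost every $\omega$ with $\delta(\omega)>\delta'$ lies in $\mathcal E_T$ for only finitely many integers $T$.

By \eqref{kappa}, each $h\in\mathcal P_T$ corresponds to a parameter vector $\mathbf h$ with $|\mathbf h|\le\exp(D^C)$. Call $\omega\in\mathcal E_T$ \emph{thin for} $h$ if the set
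\[
I=\{\tau\in[-1,1]:\omega+\tau\mathbf h\in\mathcal E_T\}
\]
has measure less than $e^{-D_1}$. On any real line parallel to $\mathbf h$, the thin points have length at most $e^{-D_1}(|\mathbf h|+CD)$. Use Fubini's theorem in the first $D+1$ coordinates, and $|\mathcal P_T|\le e^{CD^3}$. If $D_1$ is a large fixed power of $D$, the probability of being thin for some $h$ is at most $e^{-D}$. Almost surely this happens only finitely often.

Suppose that $\omega\in\mathcal E_T$ is not thin, and take $h$ from Proposition \ref{centre}. For $\tau\in I$ the periodic orbit formula gives $Z(s,\tau)=Z_{\omega+\tau\mathbf h}(s)$. For each $j\ge0$ choose $\tau_0,\ldots,\tau_j\in I$ with $|\tau_i-\tau_{i'}|\ge|i-i'|e^{-D_1}/(j+1)$. Let $p_j(s)$ be the value at $\tau_*$ of the Lagrange interpolant of $Z(s,\cdot)$ at these points, and put $p_{-1}=0$.

Consider the domain $\{|s-iT|<T^{\alpha/2},\ \Re s<T^{4\eps}\}$. On its circular side, Lagrange's formula gives
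\[
|p_j-p_{j-1}|\le\exp\big(T^{\delta'}+CD_1(j+1)\big).
\]
On its straight side, Hermite's remainder formula on $|\tau|=10$ gives $|p_j-p_{j-1}|\le C3^{-j}$. The same formula shows that $p_j(iT)\to Z(iT,\tau_*)$.

The harmonic measure of the circular side at $iT$ is $O(T^{4\eps-\alpha/2})$. This is $o(1/D_1)$ if $\eps$ is small compared with $\alpha$. The two constants theorem then gives
\[
|p_j(iT)-p_{j-1}(iT)|\le C2^{-j}\exp(T^{\delta'}).
\]
Summing, $\log|Z(iT,\tau_*)|\le T^{\delta'}+C$. This contradicts Proposition \ref{centre} once $C_0\eps<\delta-\delta'$.
\end{proof}

\section{Hubs and bridges}\label{sec-words}
The rest of the paper proves Proposition \ref{centre}. Put
\[
b=k-5,\qquad p=k^2,\qquad n=2p-1 .
\]
We use a large integer $B\ge8n$, the numbers $d=kB$ and $Y=\binom{d+2}2$, and a larger integer $Q$. They depend only on $k$ and $f_0$. We choose $B$ in Section \ref{sec-det}, and then $Q$ as required in Sections \ref{sec-hub} and \ref{sec-rank}.

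Apply Proposition \ref{alphabet} with $q_*$ large. It suffices to treat almost every $\omega$ in one neighbourhood $\OO$, which we may shrink. Reserve three letters $0,1,\#$, and disjoint sets $\mathcal Q_0,\ldots,\mathcal Q_n$ of $Q$ further letters each. The remaining $q\ge\rho^{-\delta+\eps}$ letters are \emph{data letters}.

Let $x_*$ be the fixed point of $g_0$, and $\lambda=g_0'(x_*)$. By \eqref{vary}, $\arg\lambda/\pi$ is irrational for almost every $\omega$, and we assume this.

Let $\ell=\lfloor\eps\log T/\log(1/\rho)\rfloor$. A \emph{slot} is a word of $\ell$ letters. For a word $w$ of $j\le2k$ slots,
\begin{equation}\label{size}
T^{-j\eps-2\eps^2}\le|g_w'|\le CT^{-j\eps}.
\end{equation}
Thus $k$ slots correspond to the scale $1/T$. Comparing areas gives $q^{k\ell}\le T^3$. We also put
\[
\ell'=\lceil\eps\ell/(10n)\rceil,\qquad\beta=q^{\ell'},\qquad R=q^{\lceil\eps\ell\rceil}.
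\]
Then $R\ge\beta^{3n}$, and $\beta\ge T^c$ with $c>0$ depending only on $k$ and $f_0$.

\subsection{The words}
Each slot we use has the letter $\#$ in its middle. This is followed by a binary \emph{address} of fixed length $O(\log\log T)$, and then by a \emph{label} of $\lceil\eps\ell\rceil$ letters. The other letters form the \emph{body}. Unless stated otherwise, the label and the body consist of zeros and the slot is called \emph{blank}. There are three other kinds:
\begin{itemize}
\item in a \emph{data slot} the body consists of arbitrary data letters;
\item in an \emph{option of type} $t$ the body repeats a single letter of $\mathcal Q_t$;
\item in a \emph{left} (\emph{right}) \emph{probe} one of the first (last) $Y$ letters is $1$.
\end{itemize}
We use rows $0,\ldots,n$, read cyclically. Each has $k-1$ slots, numbered $-3,\ldots,b$. The slots that are not blank are:
\[
\begin{array}{l|l|l|l}
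\text{row}&\text{data}&\text{probes}&\text{options}\\ \hline
0&5,\ldots,b-4&&\\
1&4,\ldots,b-3&\text{left, at }2,\ b-1&\text{type }0\text{ at }3\\
1<t<n&1,\ldots,b&&\text{type }t-1\text{ at }0\\
n&4,\ldots,b-3&\text{right, at }2,\ b-1&\text{type }n-1\text{ at }0,\ \text{type }n\text{ at }b-2
\end{array}
\]
In an \emph{inner} row $1<t<n$, all data slots carry the same label, which is any of the $R$ words in data letters. In addition, the first and last $|t-p|\ell'$ letters of its data stretch are set to $0$. The set of free data positions thus grows at both ends as we move towards row $p$.

The \emph{hub} runs from slot $b$ of row $n$ to slot $1$ of row $1$. It has $k+5$ slots: nine blank ones, $\sigma_-$, then data, then nine blank ones, $\sigma_+$. The remainder of the cycle is a \emph{bridge}. We provide copies of the bridge numbered $\nu\le\log^2T$. The address of a slot records its position and, in a bridge, the number $\nu$.

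Cut the cycle as $u\,v_1\cdots v_n$. Here $u$ is the hub without $\sigma_+$, and $v_1$ is $\sigma_+$ followed by the rest of row $1$. For inner $t$, $v_t$ is row $t$, and $v_n$ is row $n$ without its last slot. Let $v_n^\circ$ consist of slots $1,\ldots,b-1$ of row $n$.

In each bridge the options of types $1,\ldots,n-1$ will be fixed. All other choices are summed over, and $V_t$ denotes the resulting set of words $v_t$. Put $x(u)=g_{u\sigma_+}(x_*)$ and $x(v_t)=g_{v_t\sigma}(x_*)$, where $\sigma$ consists of the three blank slots that follow $v_t$. With $v_0=u$, define
\[
F_t=|g_{v_t}'(x(v_{t+1}))|^{iT}\quad(0\le t<n),\qquad F_n=|g_{v_n^\circ}'(x(u))|^{iT}.
\]

\subsection{Probes}
Let $\pi_j$, $0\le j<Y$, be the left probes, and let $w$ end in a blank slot. Koenigs linearization at $x_*$ gives, as $T\to\infty$,
\begin{equation}\label{left}
\frac{g_{w\pi_j}(x)-g_w(x_*)}{g_w'(x_*)}=c_1\lambda^j+o(1),\qquad c_1\ne0 .
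\end{equation}
For the right probes, and $x$ in the image of a blank slot, \eqref{chain} and Proposition \ref{alphabet}(b) give
\begin{equation}\label{right}
\xi_{w\pi_j}(x)=c_2+c_3\lambda^j+o(1),\qquad c_3\ne0 .
\end{equation}
The numbers $\lambda^{\mu_1}\bar\lambda^{\mu_2}$ are distinct. By Vandermonde's formula, the values at the $Y$ points in \eqref{left}, or in \eqref{right}, control the coefficients of any polynomial of degree at most $d$ in $(z,\bar z)$. The constant is independent of $T$.

\subsection{Correlations}
\emph{Junction} $t$, $0\le t\le n$, lies between row $t$ and the next row. We call one of these rows the \emph{source} and the other the \emph{target}. We allow every inner target, and the targets $1$ and $n$ when the source is row $0$. The direction is \emph{inward} if the target is nearer to row $p$.

Fix the bridge and the labels of both rows. If $1<t<n$, fix the option of type $t-1$. If $t=0$ or $n$, fix the probe adjacent to the hub at this junction. For each $o\in\mathcal Q_t$, the factor $F_t$ becomes a function $F_o(y,v)$ of the remaining choices $y$ in the source and $v$ in the target. Let
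\[
K_o(y)=\sum_{y'\ne y}\Big|\mathop{\mathrm{Average}}_v\ a\,F_o(y,v)\overline{F_o(y',v)}\Big|^2 .
\]
Here $a=a(o,y,y',v,\omega)$ is a prescribed amplitude whose derivatives of order $j\ge0$ in $\omega$ are $O(\log^jT)$.

\begin{lemma}\label{corr}
There is $Q_0=Q_0(k,f_0)$ such that the following holds for almost every $\omega\in\OO$ and all large integers $T$. For all the choices above and every $y$, all but at most $Q_0$ options $o$ satisfy
\[
K_o(y)\le\beta^{-1/2}\ \text{ in the inward direction},\qquad K_o(y)\le\beta^3\ \text{ otherwise}.
\]
\end{lemma}
\begin{proof}
Suppose the source is on the left; the other case is symmetric. Expand the product of $K_o(y)$ over $Q_0$ distinct options. This gives a sum over $y_o'$, and an average over $v_o,v_o'$, of terms with phase $T\,\Re\sum_o\Delta_o$, where
\[
\Delta_o=\int_{x(v_o')}^{x(v_o)}(\xi_y-\xi_{y_o'})\,dz .
\]
If $v_o\ne v_o'$, let $w_o$ be the longest common suffix of $y,y_o'$ followed by the longest common prefix of $v_o,v_o'$. It contains the option slot $o$, and no other letter of $\mathcal Q_t$. By \eqref{chain} and Proposition \ref{alphabet}(b), $\Delta_o$ is $g_{w_o}'(x_*)$ times a holomorphic function of $\omega$ that is bounded above and below.

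We claim that a term has expectation $O(T^{-\infty})$, against a smooth cutoff in $\OO$, if some $w_o$ has at most $(k-1)\ell$ letters. In that case $T\max_o|\Delta_o|\ge cT^{\eps/2}$ by \eqref{size}.

By \eqref{vary} and Proposition \ref{alphabet}(c) there are fixed polynomials $h_o$ such that $\partial_{h_o}\log g_a'=1_{a=o}+O(\eta)$ along $\Lambda$. Here $\eta$ is as small as we wish, after shrinking $\OO$. Use a partition of unity at scale $\log^{-2}T$ in the finitely many coordinates involved. On each piece choose $o$ with $|\Delta_o|$ largest. There,
\[
\Big|\partial_{h_o}\sum_{o'}\Delta_{o'}\Big|\ge\big(\ell/2-CQ_0(\eta k\ell+1)\big)|\Delta_o|\ge\ell|\Delta_o|/4 ,
\]
while derivatives of order $j$ are $O(|\Delta_o|\log^jT)$. Integration by parts along a suitable complex multiple of $h_o$ proves the claim.

It remains to count the other terms. Suppose $y'$ last differs from $y$ at position $i$ of its row. There are at most $Cq^{n_i}$ such $y'$, where $n_i$ counts the free data letters of the source up to position $i$. A row has $(k-1)\ell$ letters, so $v$ and $v'$ must agree up to position $i$. This has probability at most $q^{-n_i'}$, where $n_i'$ is the same count for the target. By construction $n_i'\ge n_i+\ell'$ in the inward direction, and $n_i'\ge n_i-2\ell'$ otherwise.

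The product therefore has expectation at most $(C\beta^{-1}\log T)^{Q_0}$, respectively $(C\beta^2\log T)^{Q_0}$. For large $Q_0$, the probability that all $Q_0$ options fail is at most $T^{-20}$. There are at most $T^{10}$ choices, and Borel--Cantelli finishes the proof.
\end{proof}

Options that fail the bound are called \emph{exceptional} for $y$. From now on $\omega$ is fixed and $T$ is large.

\section{Choosing the hub}\label{sec-hub}
Let $U$ be a set of words $u$, and let $D_u\Subset\UU$ be the Euclidean bidisc of radius $1/T$ at $x(u)$. Let $\HH$ be the direct sum of the Hardy spaces of the $D_u$. It has the orthonormal basis $(T(z-x(u)))^\mu$, $u\in U$, $\mu\in\mathbb N^2$. The span of the elements with $|\mu|\le d$ is denoted by $\HH_d$.

Put $\eta_u=C_2T|g_{u\sigma_+}'(x_*)|$, with $C_2$ so large that $T|z-x(u)|\le\eta_u/2$ on $g_{u\sigma_+}(V)$. By \eqref{size},
\begin{equation}\label{eta}
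T^{-6\eps}\le\eta_u\le T^{-4\eps}.
\end{equation}
Let $S$ be the diagonal operator with entries $\eta_u^{|\mu|}$. To $\varphi\in\HH$ we associate the function
\[
\Phi(x)=\sum_{u\in U}[g_u'(x)]^{iT}(S^{-1}\varphi)(g_ux),\qquad x\in g_{\sigma_+}(V).
\]
Within $O(1/T)$ of the real plane it is bounded by $T^2\|\varphi\|$. A bridge interacts with the hub through the two maps
\[
E\varphi(v_1)=\Phi(x(v_1)),\qquad E'\psi(v_n)=\big\langle[g_{v_n^\circ}']^{iT},\psi\big\rangle_\HH ,
\]
with values in $\ell^2(V_1)$ and $\ell^2(V_n)$. They do not depend on the options of types $1,\ldots,n-1$.

\begin{proposition}\label{frame}
There is a set $U$, defined by restricting each data slot separately, such that $|U|\ge T^{\delta-C\eps}$ with $C$ absolute, and such that for every bridge
\[
\|E\varphi\|\ge\|\varphi\|,\qquad\|E'\varphi\|\ge\|\varphi\|,\qquad\varphi\in\HH_d .
\]
\end{proposition}
\begin{proof}
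Start with all possible words $u$. Consider $E$ on $\HH_d$; the argument for the complex conjugate of $E'$ is the same. The entries of $E$ are $F_0$ times amplitudes of the kind allowed in Lemma \ref{corr}. Up to $o(1)$ and factors bounded above and below, these amplitudes are the monomials in the points \eqref{left} and their conjugates. For $E'$ they are the monomials in the points \eqref{right}, because
\begin{equation}\label{plane}
[g'(x+\zeta/T)]^{iT}=|g'(x)|^{iT}\exp\Big(\tfrac i2\big(\xi_g(x)\zeta_1+\overline{\xi_g(x)}\zeta_2\big)+O(1/T)\Big).
\end{equation}

Let $\Gamma_o$ be the Gram matrix of $E$ averaged over the $v_1$ with option $o$, and let $P_u$ be the projection on the summand $u$. By the properties of the probes, the diagonal blocks $P_u\Gamma_oP_u$ are bounded above and below. If $Q>Y^3Q_0$, then Lemma \ref{corr}, applied for each probe and each pair of monomials, gives for every $u$ an option with
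\[
\|P_u\Gamma_o(I-P_u)\|\le C\beta^{-1/4}.
\]
Let $\Pi$ be the spectral projection of $\Gamma=\sum_o\Gamma_o$ on $[0,1/\beta]$. A unit vector $\varphi$ in its range satisfies $\|P_u\Gamma_o\varphi\|\le C\langle\Gamma_o\varphi,\varphi\rangle^{1/2}\le C\beta^{-1/2}$. Consequently
\begin{equation}\label{spread}
\|\Pi P_u\Pi\|\le C\beta^{-1/2}\qquad\text{for every }u .
\end{equation}

We remove this approximate kernel by random selection, as in \cite{Rud}. Keep each possible content of each data slot independently with probability $\pi=(\log T)^{-2k}$, and let $U$ be the resulting product set. We use the matrix Chernoff bound \cite{Tr}: if $X_i$ are independent $m\times m$ matrices with $0\le X_i\le L$, and $x\ge6\|\sum\EE X_i\|$, then $\PP(\|\sum X_i\|\ge x)\le m2^{-x/L}$.

Fix the contents of the data slots after the $i$th, and sum $\Pi P_u\Pi$ over the retained contents of the first $i$. We claim that all these sums have norm at most $(C\log T)^i\pi$, except with probability $O(T^{-1})$. For $i=0$ this follows from \eqref{spread}. Given the choices in the first $i-1$ slots, each sum has independent terms of norm at most $(C\log T)^{i-1}\pi$. Its mean is at most $\pi$, since $\sum_u\Pi P_u\Pi\le I$. The Chernoff bound gives the inductive step.

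Hence with probability tending to one we have $\|\Pi1_U\Pi\|\le1/2$ for all bridges and both maps, and also $|U|\ge T^{\delta-C\eps}$. For $\varphi$ supported on $U$ it follows that $\langle\Gamma\varphi,\varphi\rangle\ge\|\varphi\|^2/(2\beta)$. There are more than $2\beta$ words $v_1$ with each option, so $\|E\varphi\|\ge\|\varphi\|$.
\end{proof}

\section{The rank of a bridge}\label{sec-rank}
For real $\theta$ and a point $c$, consider the pair
\begin{equation}\label{model}
\big(f+\tau_*\theta(f-c)/T,\ \bar f+\tau_*\theta(\bar f-\bar c)/T\big).
\end{equation}
Its inverse branches are those of $f$, preceded by a dilation about $c$. At $s=iT$ the dilation multiplies the weight by
\begin{equation}\label{weight}
(1+\tau_*\theta/T)^{-iT}=\exp\big(-i\theta-T^{-2\eps}\theta+O(\theta^2/T)\big).
\end{equation}

The \emph{variable} slots of a bridge are its data slots, its probes, and its options of types $0$ and $n$. To each possible content $\mathsf s$ of a variable slot attach a number $\theta_{\mathsf s}\in[-T^\eps,T^\eps]$. Fix also an amplitude $z>0$ with $|\log z|\le\log^4T$.

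For $w=v_1\cdots v_n$ define $\hat g_w$ by modifying $g_w$ as follows. In the inverse step that completes a variable slot $\mathsf s$, use \eqref{model} with $\theta=\theta_{\mathsf s}$ and $c=f(g_e(x_*))$, where $e$ consists of the six slots of $w\sigma_-$ starting with $\mathsf s$. In the first slot of the bridge add $T^{2\eps}\log(1/z)$ to $\theta$.

Let $\sigma'$ be the first six slots of $\sigma_-$. When $\hat g_w$ is applied to a point of $g_{\sigma'}(V)$, each of these boundedly many dilations moves the orbit by $O(T^{-1-3\eps})$.

The operator of the bridge on $\HH$ is
\begin{equation}\label{bridge}
\varphi\mapsto\sum_{u,w}[(g_u\circ\hat g_w)']^{iT}\varphi\circ g_u\circ\hat g_w=z\Psi S\varphi,
\qquad\Psi\varphi=z^{-1}\sum_w[\hat g_w']^{iT}\,\Phi\circ\hat g_w .
\end{equation}
Counting terms gives $\|\Psi\|\le T_1:=T^{4n}$.

\begin{proposition}\label{rank}
There is $c_0>0$, depending only on $k$, with the following property if $Q$ is large. Given a bridge, an amplitude $z$, and subspaces $P,P'\subset\HH_d$ of the same dimension $m$, we can choose the options of types $1,\ldots,n-1$ and the numbers $\theta_{\mathsf s}$ so that the compression of $\Psi$ from $P$ to $P'$ has at least $c_0m$ singular values $\ge1$.
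\end{proposition}

We first factor the terms of $\Psi$. Let $\chi(w)=\prod e^{-i\theta_{\mathsf s}}$, the product being over the variable slots of $w$. For $\varphi,\psi\in\HH_d$ put
\[
\varphi^*(v_1)=\max|E\varphi|+T^{-10}\|\varphi\|,\qquad\psi^*(v_n)=\max|E'\psi|+T^{-10}\|\psi\|.
\]
The first maximum is over the words that agree with $v_1$ outside slot $b-1$. The second is over the words that agree with $v_n$ outside slot $2$. By Proposition \ref{frame},
\begin{equation}\label{star}
\|\varphi^*\|_{\ell^2}\le C\|E\varphi\|,\qquad\|\psi^*\|_{\ell^2}\le C\|E'\psi\|.
\end{equation}

\begin{lemma}\label{factor}
The contribution of $w$ to $\langle\Psi\varphi,\psi\rangle$ is
\[
\chi(w)\Big(E\varphi(v_1)\,F_1\cdots F_{n-1}\,\varsigma(v_n)E'\psi(v_n)+O\big(T^{-\eps/2}\varphi^*(v_1)\psi^*(v_n)\big)\Big),
\]
where $\varsigma$ has modulus one and does not depend on $\varphi$, $\psi$ or the $\theta_{\mathsf s}$. The error depends only on the $\theta_{\mathsf s}$ occurring in $w$. It is holomorphic, with the same bound, for $|\theta_{\mathsf s}|\le2T^\eps$.
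\end{lemma}
\begin{proof}
Let $v^*$ be the part of $v_1$ before slot $b-1$. It has $k+1$ slots, so $r=|g_{v^*}'(x_*)|$ lies between $T^{-1-2\eps}$ and $CT^{-1-\eps}$. We have $|\Phi|\le T^2\|\varphi\|$ on the bidisc of radius $1/T$ at $g_{v^*}(x_*)$. Since $d\eps\ge20$, on the bidisc of radius $Cr$ the function $\Phi$ is within $T^{-10}\|\varphi\|$ of a polynomial of degree $d$. By \eqref{left} it is $O(\varphi^*(v_1))$ there. Cauchy's estimate gives
\begin{equation}\label{head}
\Phi(x)=E\varphi(v_1)+O(T^{-\eps}\varphi^*(v_1))\qquad\text{if }|x-x(v_1)|\le CT^{-1-6\eps}.
\end{equation}

At the other end write $v_n^\circ=v^-v^+$, where $v^-$ has two slots and $v^+$ has $k-8$. Put $y_0=g_{\sigma_-}(x_*)$ and use the coordinate $\zeta=T(g_{v^+}(y)-g_{v^+}(y_0))$. By \eqref{size}, on the unit bidisc in $\zeta$ we have $y\in g_{\sigma'}(V)$, and on every $D_u$ we have $|\zeta|\le CT^{-\eps}$. The moments
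\[
\mathsf m_\mu=\big\langle[g_{v^+}']^{iT}\zeta^\mu,\psi\big\rangle
\]
therefore satisfy $|\mathsf m_\mu|\le T^2(CT^{-\eps})^{|\mu|}\|\psi\|$. Let $G(\zeta)=[g_{v^-}'(g_{v^+}y)]^{iT}$, with Taylor coefficients $G_\mu$. Then $E'\psi(v_n)=\sum G_\mu\mathsf m_\mu$. Varying the probe in $v^-$ and using \eqref{plane} and \eqref{right}, we obtain
\begin{equation}\label{tail}
\sum_\mu|\mathsf m_\mu|\le C\psi^*(v_n).
\end{equation}

Now let $\zeta$ range over the unit bidisc. For $2\le t\le n$, the point $g_{v_t\cdots v_n}(y)$ is within $CT^{-1-\eps}$ of $x(v_t)$. The point $\hat g_w(y)$ is within $CT^{-1-6\eps}$ of $x(v_1)$, and $g_{v_n^\circ}(y)$ varies by $O(T^{-1-2\eps})$. The chain rule, \eqref{weight} and \eqref{head} give
\[
z^{-1}[\hat g_w']^{iT}\Phi\circ\hat g_w=[g_{v^+}']^{iT}G(\zeta)\,\chi(w)\Big(E\varphi(v_1)F_1\cdots F_{n-1}\varsigma(v_n)+O(T^{-\eps/2}\varphi^*(v_1))\Big).
\]
Here $\varsigma$ collects the phase due to the amplitude and to the first four slots of $v_n$. The error is holomorphic in $\zeta$ and in the $\theta_{\mathsf s}$. Expand it in powers of $\zeta$, pair with $\psi$, and use \eqref{tail}.
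\end{proof}

The next argument is a fourth moment computation of the kind used for random tensor networks \cite{Hay}. We write $\|\cdot\|_2$ and $\|\cdot\|_4$ for Schatten norms.

\begin{proof}[Proof of Proposition \ref{rank}]
Choose bases $\varphi_i$ of $P$ and $\psi_j$ of $P'$ such that the $E\varphi_i$ are orthonormal and the $E'\psi_j$ are orthonormal. By Proposition \ref{frame}, the singular values of the compression dominate those of the matrix $(\langle\Psi\varphi_i,\psi_j\rangle)$. Let $M$ be this matrix divided by $\prod_{1<t<n}|V_t|^{1/2}$.

Choose the options of types $1,\ldots,n-1$ uniformly and independently. Choose the $\theta_{\mathsf s}$ independently, of the form $T^\eps\theta'+\theta''$. Here $\theta'$ has a fixed smooth density supported in $[-\frac12,\frac12]$, and $\theta''$ is independent and uniform in $[0,2\pi]$. Each $e^{-i\theta_{\mathsf s}}$ is then uniform on the circle.

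\emph{Step 1: second moments.} Replace $F_t(v_t,v_{t+1})$ by zero if the option at junction $t$ is exceptional for $v_t$ or $v_{t+1}$, in an allowed direction and with $a=1$. Let $M^\circ$ be the matrix formed from the main terms of Lemma \ref{factor} after this replacement, normalized like $M$. A given term is deleted with probability at most $2nQ_0/Q$.

If $w\ne w'$, some $\theta_{\mathsf s}$ occurs in $w$ but not in $w'$. Integration by parts in this variable shows that the terms for $w$ and $w'$, including their errors, are orthogonal up to $O(T^{-\infty})$. With \eqref{star} this gives
\begin{equation}\label{second}
\EE\|M^\circ\|_2^2\ge m^2/2,\qquad\EE\|M-M^\circ\|_2^2\le\eta m^2,\qquad\eta=3nQ_0/Q .
\end{equation}

\emph{Step 2: the fourth moment.} Fix the options. We show that
\begin{equation}\label{fourth}
\EE\|M^\circ\|_4^4\le C_3m^3 .
\end{equation}
In this step all constants depend only on $k$. Write $\chi(w)=\prod\chi(v_t)$. Define vectors in $\mathbb C^m$ by $L_1(v)=(E\varphi_i(v))_i$ and
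\[
L_{t+1}(v')=|V_{t+1}|^{-1/2}\sum_{v\in V_t}\chi(v)F_t(v,v')L_t(v).
\]
Define $L_t'$ in the same way from the other end, starting with $(\varsigma E'\psi_j)_j$. We regard $L_t$ and $L_t'$ as $|V_t|\times m$ matrices. For every inner $t$,
\begin{equation}\label{split}
M^\circ=|V_t|^{1/2}\sum_{v\in V_t}\chi(v)\,L_t(v)\otimes L_t'(v),
\end{equation}
and $L_t$, $L_t'$ and $\chi|_{V_t}$ are independent.

These quantities are multilinear in at most $nk$ independent families of random phases. Orthogonality and repeated use of Khintchine's inequality give
\begin{equation}\label{khin}
\EE|L_t(v)|^4+\EE|L_t'(v)|^4\le C(m/|V_t|)^2,\qquad\EE\|M^\circ\|_4^4\le\EE\|M^\circ\|_2^4\le Cm^4 .
\end{equation}
For independent matrices $X_j$, each invariant in law under multiplication by unit scalars, expanding the trace gives
\begin{equation}\label{sum}
\EE\Big\|\sum X_j\Big\|_4^4\le\Big\|\sum\EE X_jX_j^*\Big\|_2^2+\Big\|\sum\EE X_j^*X_j\Big\|_2^2+\sum\EE\|X_j\|_4^4 .
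\end{equation}
In particular $\|\sum X_j\|_*^2\le2\sum\|X_j\|_*^2$, where $\|X\|_*^4=\EE\|X\|_4^4$.

Consider one step of the recursion between two fixed labels. Let $F$ be its matrix before deletion, normalized to have unit columns, and let $\Gamma=F^*F$. Let $L$ be a fixed matrix whose rows at the deleted sources vanish, and let $H=LL^*$. Deleting targets can only decrease the norm.

The expectation $\EE\,\overline{\chi(y_1)}\chi(y_2)\overline{\chi(y_3)}\chi(y_4)$ vanishes unless $\{y_1,y_3\}$ and $\{y_2,y_4\}$ have the same contents in each slot. In such a quadruple any three words determine the fourth. Summing over these quadruples,
\begin{align*}
\EE\|F\chi L\|_4^4&\le\sum|\Gamma_{y_1y_2}H_{y_2y_3}\Gamma_{y_3y_4}H_{y_4y_1}|\\
&\le\sum|\Gamma_{y_1y_2}|^2|H_{y_4y_1}|^2\le\big(1+\max_yK_o(y)\big)\|L\|_4^4 ,
\end{align*}
where the maximum is over the retained sources.

Let $L_{t,j}$ be the part of $L_t$ with label $j$. By \eqref{sum}, applied conditionally on $L_t$, each step multiplies $\sum_j\|L_{t,j}\|_*^2$ by at most $C(1+\max K_o)^{1/2}$. The sum over the new labels is compensated by the normalization. Also $\|L_t\|_*^2\le\sum_j\|L_{t,j}\|_*^2$ and $\|L_1\|_4^4=m$. Lemma \ref{corr} now gives
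\begin{equation}\label{four-L}
\EE\|L_p\|_4^4\le Cm,\qquad\EE\|L_t\|_4^4\le C\beta^{3n}m\le CRm\quad(1<t<n),
\end{equation}
and likewise for $L_t'$.

Split \eqref{split} according to the label of $v$, and apply \eqref{sum} conditionally on $L_t$ and $L_t'$. The first term on the right is
\[
|V_t|^2\sum_{v,v'}|L_t'(v)|^2|L_t'(v')|^2\,|\langle L_t(v),L_t(v')\rangle|^2 .
\]
By \eqref{khin} its expectation is at most $Cm^2\EE\|L_t\|_4^4$. The second term is symmetric. Hence
\begin{equation}\label{rec}
\EE\|M^\circ\|_4^4\le Cm^2\big(\EE\|L_t\|_4^4+\EE\|L_t'\|_4^4\big)+R^{-1}\max_j\EE\|M_j^\circ\|_4^4 .
\end{equation}
Here $M_j^\circ$ is defined and normalized like $M^\circ$, with $V_t$ replaced by its part with label $j$.

Estimates \eqref{khin}, \eqref{four-L} and \eqref{rec} remain valid after such replacements in other rows. Apply \eqref{rec} at $t=p$, and then at each other inner row in turn. We get
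\[
\EE\|M^\circ\|_4^4\le Cm^3+CR^{-(n-2)}m^4 .
\]
Since $R^{n-2}\ge Yq^{k\ell}\ge m$, this proves \eqref{fourth}.

\emph{Step 3: a good outcome.} Write the squared singular values of $M^\circ$ as $mx_i$. By \eqref{second} and \eqref{fourth} there is an outcome with
\[
\sum_{i=1}^m\Big(x_i-\frac{x_i^2}{8C_3}\Big)\ge\frac m4+\frac{\|M-M^\circ\|_2^2}{8\eta m}.
\]
Each summand is at most $2C_3$. So at least $m/(16C_3)$ of the $x_i$ are $\ge1/8$, and $\|M-M^\circ\|_2^2\le16C_3\eta m^2$. If $Q$ is large, $M-M^\circ$ has at most $m/(32C_3)$ singular values above $\sqrt{m/32}$. Then $M$ has at least $m/(32C_3)$ singular values $\ge\sqrt{m/32}$. Undoing the normalization finishes the proof.
\end{proof}

\section{Lower bounds on the determinant}\label{sec-det}
\begin{proposition}\label{lift}
If $B$ is large in terms of $k$, there is a sum $A$ of operators \eqref{bridge}, belonging to $O(\log T)$ different bridges with amplitudes at most $T^B$, such that
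\[
\log|\det(I-A)|\ge2|U|,\qquad\|(I-A)^{-1}\|\le\exp(C\log^2T).
\]
\end{proposition}
\begin{proof}
Let $\Theta=\max(1,T^BS)$ and $S'=\min(1,T^BS)$. With amplitudes $z_\nu=T^B\zeta_\nu$ and $X=\sum\zeta_\nu\Psi_\nu$ we have
\[
I-A=W\Theta,\qquad W=\Theta^{-1}-XS' .
\]
By \eqref{eta} and $d=kB$, on $\HH_d^\perp$ we have $\Theta=1$, and there $S'$ has trace norm at most $T^{-B}\le T_1^{-2}$.

Put $m_0=\dim\HH_d$, $m_\nu=(1-c_0/2)^\nu m_0$ and $\gamma_\nu=T_1^{-2-4\nu}$. Starting with $W_0=\Theta^{-1}$, we add bridges one at a time so that
\begin{equation}\label{ind}
W_\nu\text{ has at most }m_\nu\text{ singular values below }\gamma_\nu,\qquad\|W_{\nu+1}-W_\nu\|\le\gamma_\nu T_1^{-2}.
\end{equation}
The amplitudes chosen below keep $\|X\|\le1$.

Let $K$ and $K'$ be the right and left singular spaces of $W_\nu$ for the singular values below $\gamma_\nu$. They have the same dimension $m\le m_\nu$. If at least $c_0m/2$ of these singular values are $\ge\gamma_{\nu+1}$, we leave the next bridge unused. Suppose this is not the case.

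A unit vector $\varphi\in K$ satisfies $\|\Theta^{-1}\varphi\|\le\gamma_\nu+\|S'\varphi\|$. Since $\max(\Theta^{-1},S')=1$, this forces $\|S'\varphi\|\ge1/3$. A unit vector $\psi\in K'$ satisfies $\|\Theta^{-1}\psi-S'X^*\psi\|\le\gamma_\nu$. So both $S'\varphi$ and $\psi$ are within $2T_1^{-2}$ of $\HH_d$.

Apply Proposition \ref{rank} to the projections of $S'K$ and $K'$ on $\HH_d$, using the next bridge and $\zeta=\gamma_\nu T_1^{-3}$. The compression of $\Psi S'$ from $K$ to $K'$ then has at least $c_0m$ singular values $\ge1/5$.

Set $W_{\nu+1}=W_\nu-\zeta\Psi S'$. Its block from $K^\perp$ to $K'^\perp$ has an inverse of norm at most $2/\gamma_\nu$. The Schur complement differs from the block $K\to K'$ by at most $2\zeta^2T_1^2/\gamma_\nu=2\zeta/T_1$. Moreover $W_\nu|_K$ is within $\gamma_{\nu+1}=\zeta/T_1$ of an operator of rank less than $c_0m/2$. The Schur complement thus has at least $c_0m/2$ singular values $\ge\zeta/10$. The triangular factors in the block decomposition, and their inverses, have norm at most $2$. This proves \eqref{ind}.

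After $O(\log T)$ steps $m_\nu<1$, and we stop. The final operator $W$ has at most $m_\nu$ singular values below $\gamma_\nu/2$ for every $\nu$. This gives the bound on the inverse.

Also, $W-I$ is the sum of an operator of rank at most $m_0$ and one of trace norm at most $1/2$. So after removing at most $m_0$ of the smallest singular values, the product of the rest is at least $1/2$. It follows that
\[
\log|\det W|\ge-1-m_0\log(2/\gamma_0)-4\log T_1\sum_\nu m_\nu\ge-C_4m_0\log T ,
\]
where $C_4$ depends only on $k$.

On the other hand, \eqref{eta} gives $\Theta\ge T^{B/2}$ when $|\mu|\le d/12$. Hence
\[
\log\det\Theta\ge\frac B{600}\,m_0\log T .
\]
Choose $B\ge600(C_4+1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{centre}]
Consider the points of $\Lambda$ whose itineraries alternate between hubs with $u\in U$ and the bridges used in Proposition \ref{lift}. Call a cell of depth $j_1=6\ell N$ \emph{legal} if it meets the forward orbit of such a point.

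By Proposition \ref{alphabet}(c), a legal cell determines the division of its itinerary into letters. The letters $\#$ and the addresses then determine the slots and their positions. All our rules involve at most two consecutive slots. Therefore an orbit that stays in legal cells follows the rules.

By Proposition \ref{alphabet}(a) we have $\rho\le e^{-cN}$. So there is $j_2$ with $j_1\le j_2\le C\eps\log T$ such that the cells of depth $j_2-1$ have diameter at most $T^{-6\eps}$. Here $C$ depends only on $f_0$. Define $h_0=\theta(f-c)/T$ on $\Omega_{j_2}$, with $\theta$ and $c$ locally constant as follows:
\begin{itemize}
\item on a legal cell whose itinerary starts with a variable slot of a bridge, use the values from Section \ref{sec-rank};
\item on the other legal cells, $\theta=0$;
\item on each remaining cell $e$ of depth $j_2$, take $\theta=T^{3\eps}$ and $c\in f(e)$.
\end{itemize}
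Then $|h_0|\le CT^{-1-3\eps}$ and $|h_0'|\le CT^{-1+3\eps}$. By Lemma \ref{runge} and rounding of coefficients, there is $h\in\mathcal P_T$ with $|h-h_0|\le\exp(-T^\eps)$ on $\Omega_{j_2+2}$. For small $\eps$ this set contains the $T^{-1/2}$-neighbourhood of $\JJ$.

Thus $Z(s,\tau)$ is defined and holomorphic for $|\tau|\le10$. For $\Re s\ge0$ and $|\Im s|\le2T$, an orbit of period $j$ has weight at most $\exp(j(CT^{3\eps}-c\,\Re s))$. The periodic orbit formula gives $|Z(s,\tau)|\le2$ for $\Re s\ge T^{4\eps}$.

Let $\LL$ be the transfer operator at $(s,\tau)=(iT,\tau_*)$. Let $\LL_0$ be obtained by replacing $h$ with $h_0$ and dropping the branches that land outside the legal cells. By \eqref{weight}, the dropped branches have weight $O(\exp(-T^\eps))$. The restriction operator of Section \ref{sec-red} has trace norm $O(T^\delta)$, so
\begin{equation}\label{close}
\|\LL-\LL_0\|_1\le\exp(-T^\eps/2).
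\end{equation}

Let $\Pi$ be multiplication by the indicator function of the cell $g_{\sigma'}(V)$. Legal orbits visit this cell once in each cycle. So $\LL_1=\LL_0(I-\Pi)$ is nilpotent of order $O(\log T)$, and
\[
I-\LL_0=(I-\LL_1)\big(I-(I-\LL_1)^{-1}\LL_0\Pi\big).
\]
The first return operator $\Pi(I-\LL_1)^{-1}\LL_0\Pi$ is the sum over the cycles $uw$ in \eqref{bridge}. It factors as $\mathcal K\mathcal R$, where $\mathcal R$ is restriction to the bidiscs $D_u$, and $\mathcal R\mathcal K=A$. Hence
\[
\det(I-\LL_0)=\det(I-A).
\]
All the operators just introduced, and $(I-\LL_1)^{-1}$, have norm at most $\exp(C\log^2T)$. Since $(I-\mathcal K\mathcal R)^{-1}=I+\mathcal K(I-A)^{-1}\mathcal R$, the same bound holds for $(I-\LL_0)^{-1}$.

By \eqref{close}, therefore, $Z(iT,\tau_*)=(1+o(1))\det(I-A)$. Propositions \ref{lift} and \ref{frame} give
\[
\log|Z(iT,\tau_*)|\ge|U|\ge T^{\delta-C_0\eps}.\qedhere
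\]
\end{proof}

\section{Final comments}
Theorem \ref{main} identifies the exponent $1+\delta$, but it falls short of Christianson's conjecture in two ways.

First, the region has width $T^\alpha$ instead of a constant. The loss occurs in Section \ref{sec-red}, where the width must exceed a power of the degree of $h$.

Second, that degree tends to infinity with $T$. The argument therefore needs infinitely many parameters, and it gives no information about an individual rational map. It does show that every hyperbolic rational map with a Cantor Julia set is a limit, uniformly near that set, of holomorphic maps that attain the exponent. In particular, no argument using only holomorphy and expansion near $\JJ$ can bring the exponent of $N_\alpha$ below $1+\delta$.

\end{document}
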